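\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
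\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sR}{\mathsf R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rhob}{\overline\rho}
\newcommand{\rb}{\overline r}
\newcommand{\tF}{\widetilde F}
\newcommand{\tv}{\widetilde v}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cu}{\mathrm{cu}}

\title{A converse to Scholze's theorem: torsion classes over CM fields from residually reducible cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the problem of showing that a given mod $p$ Galois representation occurs in the cohomology of an arithmetic locally symmetric space. Let $F$ be an imaginary CM field, let $n\geq 2$, and let $p$ be a prime. A neat open compact subgroup $U\subset\GL_n(\bbA_F^\infty)$ determines a manifold
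\[ X^U_{\GL_n}=\GL_n(F)\backslash\GL_n(\bbA_F)/U\times\mathbb R^\times U_\infty, \]
with $U_\infty$ a maximal compact subgroup at infinity. Fix a finite set $S$ of rational primes containing $p$ and the primes ramified in $F$. We say that $U$ has level $S$ if it is maximal at every place $w$ not above $S$. The Hecke operators $T_w^j$ at these places then act on cohomology, and one has the following result \cite{Sch}.

\begin{theorem}[Scholze]\label{thm_scholze}
For each system of eigenvalues $(a_w^j)$ occurring in $H^\ast(X^U_{\GL_n},\overline\bbF_p)$ there is a continuous semisimple representation $\rhob:G_{F,S}\to\GL_n(\overline\bbF_p)$ such that $\rhob(\Frob_w)$ has characteristic polynomial $\sum_j(-1)^jq_w^{j(j-1)/2}a_w^jX^{n-j}$.
\end{theorem}

We call such a representation \emph{automorphic of level $S$}. Since $U$ may be arbitrarily small at $p$, other coefficient systems give nothing new. Newton and Thorne \cite{NT} lift an irreducible $\rhob$ to a Hecke algebra acting in the derived category, modulo an ideal whose fourth power is zero. Their motivation was automorphy lifting, and lifting theorems have since been proved \cite{ACC,CN}. These theorems take the automorphy of $\rhob$ as a hypothesis.

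The analogue of Serre's conjecture predicts that every irreducible $\rhob$ is automorphic (cf.\ \cite{Fig,ADP,CV}). The predicted classes need not lift to characteristic zero, and they cancel in Euler characteristics, so the trace formula does not detect them. There are few ways to produce them. Allen, Khare and Thorne \cite{AKT} use elliptic curves when $n=2$ and $p\leq5$. Treumann and Venkatesh \cite{TV} transfer classes to a group from the fixed points of an automorphism of order $p$.

Theorem \ref{thm_scholze} is proved, following \cite{HLTT}, by means of the quasi-split unitary group $G=U(n,n)$ over the maximal totally real subfield $F^+$ of $F$. An eigenclass for $\GL_n$ contributes to the boundary cohomology of $G$, and is shown to be congruent to a cusp form on $G$. The residual representation of this cusp form is
\[ \rb=\rhob\oplus\rhob',\qquad \rhob'=\rhob^{c,\vee}\otimes\epsilon^{1-2n}. \]
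Our aim is to run this construction backwards: given only a cusp form with residual representation $\rb$, we show that the eigenclass for $\GL_n$ exists. We need the following conditions, in which $\tF$ is the Galois closure of $F$ over $\bbQ$ and $\omega=\epsilon\bmod p$.

\begin{definition}\label{def_generic}
A continuous representation $\rhob:G_{F,S}\to\GL_n(\overline\bbF_p)$ is \emph{$S$-generic} if:
\begin{enumerate}
\item[\textup{(G1)}] The image of $G_{\tF}$ under $\rhob\times\rhob'$ contains a conjugate of $\SL_n(\bbF_p)\times\SL_n(\bbF_p)$.
\item[\textup{(G2)}] For some $g_0\in G_{\tF}$, both $\rhob(g_0)$ and $\rhob'(g_0)$ are scalar, with ratio $\lambda$ such that the five elements $1$, $\lambda^{\pm1}$, $\lambda^{\pm1}\omega(g_0)$ are distinct.
\item[\textup{(G3)}] $\rb$ is decomposed generic: there is a prime $\ell\notin S$, completely split in $F$, such that for each $w|\ell$ no two of the $2n$ eigenvalues of $\rb(\Frob_w)$ have ratio $\ell$.
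\item[\textup{(G4)}] For $w$ above $S-\{p\}$ and $|j|\leq1$, the restrictions of $\rhob$ and $\rhob'\otimes\omega^j$ to $G_{F_w}$ have no common constituent.
\item[\textup{(G5)}] For $w|p$, the representation $\rb|_{G_{F_w}}$ is a successive extension of $2n$ characters, no two of which have ratio $1$ or $\omega^{\pm1}$ on inertia.
\end{enumerate}
\end{definition}

The conditions which keep $\rhob$ and $\rhob'$ apart locally can be arranged for large $p$ by twisting by a Dirichlet character (Lemma \ref{lem_twist}). Here is our main theorem.

\begin{theorem}\label{thm_main}
Suppose that $F$ contains an imaginary quadratic field and that $p$ splits completely in $F$. Let $\rhob:G_{F,S}\to\GL_n(\overline\bbF_p)$ be $S$-generic. Suppose that there is a cuspidal cohomological automorphic representation $\pi$ of $G(\bbA_{F^+})$, ordinary at $p$ and unramified outside $S$, whose residual Galois representation is $\rhob\oplus\rhob'$. Then $\rhob$ is automorphic of level $S$.
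\end{theorem}

The theorem includes the case of Bianchi groups, where $F$ is imaginary quadratic and $n=2$. No characteristic zero lift of $\rhob$ is assumed, and there is no hypothesis on Selmer groups. For generic $\rhob$, it reduces Serre's conjecture for $\GL_n$ over $F$ to the existence of an ordinary cusp form on $G$, a question in characteristic zero about a group with discrete series. It does not prove Serre's conjecture itself, and it does not identify the weight or the degree of the class.

If $\rhob$ occurs in the ordinary part of cohomology, then a form $\pi$ as in the theorem exists (Proposition \ref{prop_forward}). One can therefore apply known functoriality to $\pi$ and return to $\GL_n$. We illustrate this with base change in Corollary \ref{cor_bc}.

Let us outline the proof. Put $t=n[F^+:\bbQ]$, and suppose that $\rhob$ is not automorphic. Then the boundary cohomology of $G$ vanishes at $\rb$. By \cite{CS,Kos}, the localized cohomology of the Shimura variety is concentrated in the middle degree, so Taylor--Wiles patching gives Cohen--Macaulay modules. We show in three steps that these modules cannot exist.

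First, the centralizer $\mathbb G_m$ of $\rb$ gives a grading on the polarized deformation ring, and it is the part of degree zero which acts on cohomology (cf.\ \cite{BC09,WE}). Taylor--Wiles places cannot remove the obstructions in degrees $\pm1$. We choose them so that, modulo $p$, the surviving equations are
\begin{equation}\label{eq_intro} A^+b^+=0,\qquad A^-b^-=0, \end{equation}
where $b^\pm$ are vectors of variables of degree $\pm1$ and $A^\pm$ are matrices of \emph{independent} variables. This lets us change the ordinary filtration of $\pi$, and find a generic point $\fp$ of the reducible locus in the support of a patched module.

Second, the grading defines a line bundle $\cL$ on the punctured spectrum at $\fp$. The Galois action on the cohomology of the Shimura variety forces the patched module to be a sum of copies of $\cN\otimes\cL^j$ there, for a single sheaf $\cN$ and all $0\leq j\leq t$. This is where the signature $(n,n)$ is used.

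Third, we vary the lattice in a tame type at $p$. Write $N_j$ for the sections of $\cN\otimes\cL^j$. Two Serre weights do not occur at $\fp$, and the range of exponents $j$ is wide enough for this to imply
\[ N_0=\sum_ix_iN_{-1},\qquad N_{-1}=\sum_iy_iN_0 \]
for certain elements $x_i,y_i$ of degrees $1,-1$. This contradicts Nakayama's lemma.

Several of these ideas have precedents. The closest work on residually reducible patching is that of Skinner--Wiles \cite{SW}, Allen--Newton--Thorne \cite{ANT} and Dotto--Thorne \cite{DT}; the last also uses Taylor--Wiles places to control the reducible locus. Those papers prove the automorphy of irreducible lifts, rather than of residual constituents. Our choice of places resembles the use of governing fields for pairings on Selmer groups \cite{Smi}. The change of filtration follows Gee's approach to companion forms \cite{Gee}, and the comparison of lattices is modelled on Emerton--Gee--Savitt \cite{EGS}. The use of the congruence relation goes back to \cite{BLR,Nek}. We were guided by Zhu's conjectural description of cohomology by sheaves on a stack of Galois representations \cite{Zhu}, but do not use it.

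The paper is organized as follows. In \S\ref{sec_prelim} we collect three algebraic and local results. In \S\ref{sec_def} we construct the graded deformation rings and establish (\ref{eq_intro}). In \S\ref{sec_coh} we construct the patched modules. In \S\ref{sec_main} we prove Theorem \ref{thm_main} and give the application.

\subsection{Notation}

We fix $F,p,S$ and $\rhob$ as in Theorem \ref{thm_main}, a complex conjugation $c\in G_{F^+}$, and an isomorphism $\overline\bbQ_p\cong\mathbb C$. We put $d=[F^+:\bbQ]$, $t=dn$ and $D=dn^2$. Note that $t\geq2$, and that (G5) forces $p>4n$. For each place $v|p$ of $F^+$ we choose a place $\tv|v$ of $F$, and identify $G(F_v^+)$ with $\GL_{2n}(F_{\tv})=\GL_{2n}(\bbQ_p)$.

We let $k$ be a sufficiently large finite field, $\cO=W(k)$ and $E=\cO[1/p]$. Teichm\"uller lifts are written $[\cdot]$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For the spaces $X_G^U$, their boundaries $\partial\overline X{}_G^U$, coefficient systems and Hecke algebras we follow \cite{NT}. Ordinary parts are as in \cite[\S5.2]{ACC}.

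\section{Preliminaries}\label{sec_prelim}

\subsection{Graded rings}

By a \emph{graded local ring} we mean a quotient $R$ of a power series ring over $\cO$, in finitely many variables of degrees $0,1,-1$, by homogeneous power series. We write $R_{(i)}$ for its part of degree $i$. This is a finite module over the complete Noetherian local ring $R_{(0)}$.

Put $\cX(R)=\Spec R_{(0)}$. Let $\cX(R)^\red$ be the closed subscheme defined by $R_{(1)}R_{(-1)}$, and let $\cX(R)^\irr$ be its complement. On $\cX(R)^\irr$ the module $R_{(1)}$ defines a line bundle $\cL$, and $R_{(i)}$ defines $\cL^i$. Dividing $R$ by a homogeneous element amounts, on this open set, to taking the zero scheme of the corresponding section.

\begin{lemma}\label{lem_model}
Let $\cT$ be an equidimensional complete Noetherian local $k$-algebra with residue field $k$, placed in degree $0$. Let
\begin{equation}\label{eq_model} R=\cT[[a,A^+,A^-,b^+,b^-]]/(A^+b^+,A^-b^-), \end{equation}
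where $a$ is a tuple of variables of degree $0$, $A^\pm$ is an $l^\pm\times m^\pm$ matrix of variables of degree $0$, and $b^\pm$ is a column of $m^\pm$ variables of degree $\pm1$. Put $\delta^\pm=m^\pm-l^\pm$ and $z=\dim\cX(R)^\red$.
\begin{enumerate}
\item $\cX(R)^\irr$ is non-empty if and only if $m^+,m^-\geq1$. It then has points above the closed point of $\Spec\cT$, and each such point lies on all of its irreducible components.
\item The closure of each component of $\cX(R)^\irr$ has dimension $z+\delta^++\delta^--1$. If $\delta^+,\delta^-\geq1$, it contains a generic point of $\cX(R)^\red$.
\item If $\delta^+=0$ or $\delta^-=0$, the closure of $\cX(R)^\irr$ contains no generic point of $\cX(R)^\red$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $m^\pm\geq1$. In affine space over $k$, the locus $A^\pm b^\pm=0$, $b^\pm\neq0$ is a vector bundle over a product of two punctured affine spaces. Its closure is a geometrically integral cone. Let $I$ be the ideal of this cone. It is homogeneous for our grading too, and its image in $R$ is killed by a power of $R_{(1)}R_{(-1)}$.

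For a prime $\fq$ of $\cT$, the ring $R/(\fq,I)$ is a domain, because the graded ring of its filtration by total degree in the variables is one. If $\fq$ is minimal, this domain has dimension $z+\delta^++\delta^-$. The direct sum of its homogeneous parts is finitely generated and of transcendence degree one over the part of degree zero, so that part has dimension one less. These rings give the components of $\cX(R)^\irr$, while the maximal ideal of $\cT$ gives the closed fibre. This proves (1) and the dimension formula.

If $\delta^\pm\geq1$, all matrices of the given sizes have non-zero kernel. Then $I\subset(b^+,b^-)$, which finishes (2). If $\delta^+=0$, then $\det A^+$ kills $R_{(1)}$ and lies in no minimal prime of $\cT[[a,A^+,A^-]]$. The case $\delta^-=0$ is the same.
\end{proof}

\subsection{Two-dimensional representations of $G_{\bbQ_p}$}\label{sec_gl2}

Let $\alpha,\alpha':G_{\bbQ_p}\to k^\times$ be characters whose ratio on inertia is not $1$ or $\omega^{\pm1}$. Choose an idempotent of $\cO[[G_{\bbQ_p}]]$ which $\alpha\oplus\alpha'$ sends to $\diag(1,0)$. The lifts which also send it to $\diag(1,0)$ are represented by a graded local ring
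\[ \sR=\cO[[u_1,u_2,u_3,u_4,x,y]]. \]
Here the $u_i$ have degree $0$. The variables $x$ and $y$ have degrees $1$ and $-1$, and generate the ideals of upper right and lower left entries.

Let $\sR^+$ be the quotient over which $y=0$ and the diagonal characters agree on inertia with $[\alpha]$ and $[\alpha'\omega]\epsilon^{-1}$. Let $\sR^-$ be the quotient over which $x=0$ and they agree on inertia with $[\alpha\omega]\epsilon^{-1}$ and $[\alpha']$. Both are formally smooth of relative dimension $3$ over $\cO$.

For a non-scalar tame inertial type $\tau$, let $\sR^\tau$ be the reduced flat quotient whose points are potentially crystalline of type $\tau$ and weights $\{0,1\}$. Let $\Theta(\tau)$ be the corresponding irreducible representation of $\GL_2(\bbF_p)$ over $E$. We normalize it so that an irreducible smooth representation $\Pi$ of $\GL_2(\bbQ_p)$ has type $\tau$ exactly when $(\Pi\otimes\Theta(\tau))^{\GL_2(\bbZ_p)}\neq0$. Put $\tau^+=[\alpha]\oplus[\alpha'\omega]$ and $\tau^-=[\alpha\omega]\oplus[\alpha']$.

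\begin{proposition}\label{prop_gl2}
There are cuspidal tame types $\tau^\cu,\tau_\ast^+,\tau_\ast^-$ and irreducible $k[\GL_2(\bbF_p)]$-modules $\sigma^+,\sigma^-$ with the following properties.
\begin{enumerate}
\item The reduction of $\Theta(\tau^\cu)$ has constituents $\sigma^+$ and $\sigma^-$. The reduction of $\Theta(\tau^\pm)$ has two constituents: one is $\sigma^\pm$, and the other occurs in the reduction of $\Theta(\tau_\ast^\pm)$.
\item Suppose that a potentially crystalline representation of weights $\{0,1\}$ has reducible reduction. On inertia, the characters of the reduction are $\{\alpha,\alpha'\}$ if the type is $\tau^\cu$, and $\{\alpha\omega^{\mp1},\alpha'\omega^{\pm1}\}$ if the type is $\tau_\ast^\pm$. They form one of these two pairs if the type is $\tau^\pm$.
\item We have $\sR^{\tau^\pm}=\sR^\pm$. After multiplying $y$ by a unit of degree zero, the ring $\sR^\cu=\sR^{\tau^\cu}$ satisfies
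\[ xy=p,\qquad \sR^\cu/(y)=\sR^+/(p),\qquad \sR^\cu/(x)=\sR^-/(p). \]
\end{enumerate}
\end{proposition}
\begin{proof}
Parts (1) and (2) are read off from \cite[\S3.1]{CDT} and \cite[\S6]{Sav}. In the covariant conventions used there, twist so that the two characters are $\omega^{j+1}$ and $1$ on inertia, with $1\leq j\leq p-4$. The two weights are $\Sym^j$ and $\Sym^{p-3-j}\otimes\det^{j+1}$. The principal series containing the first also contains $\Sym^{p-1-j}\otimes\det^j$. This occurs in the cuspidal type $[\omega_2^j]\oplus[\omega_2^{pj}]$, where $\omega_2$ is a fundamental character of level two. The reducible reductions of that type have characters $\omega^j$ and $\omega$. The other sign is symmetric.

By \cite[Theorem 7.2.1]{EGS}, the rings $\sR^{\tau^\pm}$ are formally smooth of relative dimension $3$, so they equal their quotients $\sR^\pm$. The same theorem shows that $\sR^\cu$ is regular, and that its special fibre is the reduced union of those of $\sR^+$ and $\sR^-$. For suitable $u_i$ this union has ideal $(p,u_3,u_4,xy)$. Regularity then forces $xy$ to be $p$ times a unit.
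\end{proof}

We also put $\sR^0=\sR^\cu/(x,y)$.

\subsection{Characteristic polynomials}

The following is a version over Artinian rings of an argument of Nekov\'a\v r \cite{Nek}.

\begin{lemma}\label{lem_CH}
Let $\Lambda$ be an Artinian local $\bbQ$-algebra with residue field $\kappa$. Let $\Gamma\to\GL_{2n}(\Lambda)^d$ be a group homomorphism whose reduction has Zariski dense image in $\GL_{2n,\kappa}^d$, and let $W=(\wedge^n\Lambda^{2n})^{\otimes d}$. Let $M$ be a $\Lambda[\Gamma]$-module, finite over $\Lambda$, on which each $g\in\Gamma$ satisfies the characteristic polynomial of $g$ on $W$. Then every element of $\Lambda[\Gamma]$ which kills $W$ kills $M$.
\end{lemma}
\begin{proof}
Choose a coefficient field $\kappa\subset\Lambda$. Let $\mathbf H$ be the Zariski closure of $\Gamma$ in the $\kappa$-group $\Res^\Lambda_\kappa\GL_{2n}^d\times\mathrm{Aut}_\Lambda(M)$. The polynomial identity holds on $\mathbf H$, so the kernel $\mathbf U$ of $\mathbf H\to\GL_{2n,\kappa}^d$ is unipotent. Choose a Levi subgroup $\mathbf L\cong\GL_{2n,\kappa}^d$, with maximal torus $\mathbf T$. After conjugation we may assume that $\mathbf L$ maps to the constant matrices. Then $W=W_0\otimes_\kappa\Lambda$, where $W_0$ is a minuscule representation of $\mathbf L$.

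The identity shows that all weights of $\mathbf T$ on $M$ are weights of $W_0$. Hence $M=W_0\otimes_\kappa N=W\otimes_\Lambda N$ for some $\Lambda$-module $N$. Thus $\mathbf H$ has two actions on $M$, namely the action $h\mapsto h_1$ through $W$ and the given action $h\mapsto h_2$. They agree on $\mathbf L$, and it suffices to show that they agree on $\mathbf U$.

Let $X\in\Lie\mathbf U$ be fixed by $\mathbf T$. Let $h=s\exp X$, where $s\in\mathbf T(\kappa)$ separates the weights of $W_0$. On the weight space $M_\mu$, the operator $h_1$ is a scalar $a_\mu\in\Lambda$ lifting $\mu(s)$, and $h_2$ is $\mu(s)$ times a unipotent operator. So $h_2-a_\nu$ is invertible on $M_\mu$ for $\nu\neq\mu$, and the identity gives $h_2=h_1$.

It follows that the image of the $\mathbf L$-equivariant map $X\mapsto X_1-X_2$ from $\Lie\mathbf U$ to $\mathrm{End}_\kappa(M)$ has no vector of weight zero. But the centre of $\mathbf L$ acts trivially on $\mathrm{End}_\kappa(M)$, so every non-zero subrepresentation has such a vector. The map is therefore zero.
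\end{proof}

\section{Deformations of $\rhob\oplus\rhob'$}\label{sec_def}

In this section we use only Galois theory.

\subsection{The graded deformation ring}

Take $\rhob'(g)=\omega^{1-2n}(g)\,{}^t\rhob(cgc)^{-1}$, and let $J=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$. A lift $r$ of $\rb$ is \emph{polarized} if
\[ {}^tr(g)\,J\,r(cgc)=\epsilon^{1-2n}(g)J\qquad(g\in G_F). \]
As in \cite[\S2]{CHT}, such lifts are controlled by the $G_{F^+}$-module $\ad\rb$, on which $c$ acts by $X\mapsto-J\,{}^tXJ$. The diagonal, upper right and lower left blocks give a decomposition
\[ \ad\rb=\mathrm{Ind}_{G_F}^{G_{F^+}}\ad\rhob\ \oplus B^+\oplus B^-. \]
Every complex conjugation has trace $-n$ on $B^\pm$, so its invariants there have dimension $n(n-1)/2$. By (G1) and (G2), the four modules $B^\pm$ and $(B^\pm)^\vee(1)$ are absolutely irreducible and pairwise non-isomorphic, even over $\tF$.

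The ring $\cO[[G_{\tF}]]$ has an anti-involution $g^\ast=\epsilon^{1-2n}(g)(cgc)^{-1}$. It exchanges the simple quotients given by $\rhob$ and $\rhob'$. Choose $h=-h^\ast$ with images $1$ and $-1$ in these quotients, and $0$ in all the others. The closed subalgebra generated by $h$ contains an idempotent $e$ belonging to the residual eigenvalue $1$, and $ee^\ast=e^\ast e=0$. Lift the matrix units of the first quotient to matrix units $e_{ij}$ with $\sum_ie_{ii}=e$.

Call a polarized lift \emph{normalized} if it sends the $e_{ij}$ to the standard matrix units of the upper left block. Every polarized lift can be normalized by a change of basis: choose a generator $v_1$ of the image of $e_{11}$, put $v_i=e_{i1}v_1$, and take the dual basis in the image of $e^\ast$. The only choice is the scaling of $v_1$.

For a finite set $Q$ of places of $F^+$, let $R_Q$ represent the normalized lifts unramified outside $S\cup Q$, and let $r_Q$ be the universal lift. The tangent space of $R_Q/(p)$ is $H^1(G_{F^+,S\cup Q},\ad\rb)$. Conjugation by $\diag(z1_n,z^{-1}1_n)$ makes $R_Q$ a graded local ring. The diagonal, upper right and lower left blocks of $r_Q$ have degrees $0$, $1$ and $-1$.

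\begin{lemma}\label{lem_graded}
\begin{enumerate}
\item $R_{Q,(0)}$ is topologically generated by the traces of $r_Q$.
\item The $R_{Q,(0)}$-span of $r_Q(G_{\tF})$ consists of all matrices whose blocks have the degrees just listed.
\item Let $r:G_{F,S\cup Q}\to\GL_{2n}(\overline\bbQ_p)$ have semisimplified reduction $\rb$. Suppose that there is a perfect symmetric pairing with $\langle r(g)v,r(cgc)v'\rangle=\epsilon^{1-2n}(g)\langle v,v'\rangle$. Then $r$ is conjugate to a specialization of $r_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $R_Q$ is topologically generated by matrix entries. Using the $e_{ij}$ and $e_{ij}^\ast$, we can write each entry of degree zero as the trace of an element of $\cO[[G_F]]$. The same is true of each product of an entry of degree $1$ with one of degree $-1$. This proves (1).

The span in (2) contains the two diagonal blocks. If its upper right block were too small, its entries would be killed by a non-zero linear map $R_{Q,(1)}\to k$. This would give a non-zero class in $H^1(F^+,B^+)$ vanishing on $G_{\tF}$, which is impossible since $H^0(\tF,B^+)=0$. The lower left block is similar.

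For (3), choose a basis as above. The trace formulas used in (1) show that the diagonal blocks are integral and reduce to $\rhob$ and $\rhob'$. They also show that products of entries from the two other blocks lie in the maximal ideal. After enlarging the field of coefficients and rescaling $v_1$, both of those blocks have entries in the maximal ideal.
\end{proof}

\subsection{Local conditions}\label{sec_local}

By (G4), the local cohomology of $B^\pm$ vanishes above $S-\{p\}$. At these places a polarized deformation is therefore the same thing as a collection of deformations of the $\rhob|_{G_{F_w}}$. Let $\cT$ be the completed tensor product of their miniversal deformation rings in characteristic $p$. It is equidimensional of dimension $\sum_wh^0(F_w,\ad\rhob)$, because each framed ring is a flat complete intersection of relative dimension $n^2$ \cite[Theorem 2.5]{Sho}. For each $Q$ we fix a map $\cT\to R_{Q,(0)}/(p)$ inducing the local deformations.

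For each $v|p$ fix stable full flags of $\rhob|_{G_{F_{\tv}}}$ and $\rhob'|_{G_{F_{\tv}}}$. Write their characters as $\chi_1,\dots,\chi_n$ and $\chi_1',\dots,\chi_n'$, starting from the subrepresentation. We use the following terms.
\begin{itemize}
\item A \emph{shuffle} is a choice, for each $v|p$, of an ordering of the $2n$ characters extending these two orderings.
\item A \emph{pattern} is obtained from a shuffle by bracketing some disjoint adjacent pairs $\{\chi_i,\chi_j'\}$ and forgetting the order inside each bracket.
\item A \emph{labelled pattern} is a pattern with a label $+$, $-$, $0$ or $\cu$ on each bracket. It is \emph{smooth} if no label is $\cu$.
\end{itemize}
Number the positions in a shuffle from $0$ to $2n-1$.

A pattern $P$ determines a stable partial flag of each $\rb|_{G_{F_{\tv}}}$. Let $R_Q^P$ be the quotient of $R_Q$ over which these flags lift, and each unbracketed character $\psi$ in position $j$ lifts to a character equal to $[\psi\omega^j]\epsilon^{-j}$ on inertia. The lifted flags are unique by (G5), and $R_Q^P$ is a graded quotient.

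Consider a bracket $\{\chi,\chi'\}$ in positions $j,j+1$. Its graded piece, twisted by $\epsilon^j$, lifts $\alpha\oplus\alpha'$ with $\alpha=\chi\omega^j$ and $\alpha'=\chi'\omega^j$. A choice of homogeneous basis gives a graded map $\sR\to R_Q^P$. We write $x_i,y_i$ for the images of $x,y$ at the $i$th bracket. If $\cD$ is a labelling of $P$, we define $R_Q^\cD$ by imposing the quotient $\sR^+$, $\sR^-$, $\sR^0$ or $\sR^\cu$ at each bracket.

We regard $\chi$ as preceding $\chi'$ if the label is $+$, and $\chi'$ as preceding $\chi$ if it is $-$. If the label is $0$, neither precedes the other. When all labels are $\pm$, the ring $R_Q^\cD$ depends only on the resulting shuffle $s$, and we denote it by $R_Q^s$. For smooth $\cD$ put
\begin{align*}
\delta^+(\cD)&=\#\{(v,i,j):\chi_i\text{ precedes }\chi_j'\text{ at }v\}-dn(n-1)/2,\\
\delta^-(\cD)&=\#\{(v,i,j):\chi_j'\text{ precedes }\chi_i\text{ at }v\}-dn(n-1)/2.
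\end{align*}
Then $\delta^+(\cD)+\delta^-(\cD)$ is $t$ minus the number of labels $0$.

By (G5), a ratio of two of the $2n$ characters has $h^0=h^2=0$ and $h^1=1$. So a smooth $\cD$ defines, on $k$-algebras, an unobstructed local condition at each $v|p$. Its tangent space in $H^1(F_v^+,B^+)$ depends only on the set of pairs with $\chi_i$ preceding $\chi_j'$, and has dimension equal to their number. The analogous statement holds for $B^-$. In degree zero the tangent space has dimension $h^0+n(n-1)$.

Finally, a \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of places of $F^+$ with the following properties. Their residue characteristics are distinct, lie outside $S$, split completely in $\tF$, and are $1$ modulo $p^N$. For each $v\in Q$ we are given $\tv|v$ and an ordering of the eigenvalues of $\rb(\Frob_{\tv})$, which are distinct.

At such a place $B^\pm$ has no local cohomology, and every lift is a sum of tame characters. Thus $R_{Q,(0)}$ is an algebra over $\cO[\Delta_Q]$, where $\Delta_Q$ is the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^{2n}$. Moreover, local lifts are unobstructed on $k$-algebras satisfying $\fm^{p^N}=0$.

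\subsection{The choice of Taylor--Wiles places}

\begin{proposition}\label{prop_TW}
There are an integer $q\geq t$ and Taylor--Wiles sets $Q_N$ of level $N$ and size $q$, for all $N\geq1$, with the following property. For each smooth $\cD$ there is a ring of the form \textup{(\ref{eq_model})}, independent of $N$, which is isomorphic modulo $\fm^{p^N}$ to $R_{Q_N}^\cD/(p)$ as a graded $\cT$-algebra. Its invariants are
\[ \delta^\pm=\delta^\pm(\cD),\qquad z=2nq+1-t, \]
and $m^\pm$ is the dimension of the Selmer group $H^1_\cD(F^+,B^\pm)$.
\end{proposition}
\begin{proof}
Let $K/\tF$ be the extension cut out by $\rb$ and $\omega$, and let $K_\infty=K(\mu_{p^\infty})$. The element $g_0$ is central in $\Gal(K_\infty/\tF)$. It acts by a scalar other than $1$ on each of $\ad\rhob(1)$, $B^\pm$ and $(B^\pm)^\vee(1)$. Hence, for these modules, restriction to $G_{K_\infty}$ is injective on $H^1$.

Since $\SL_n(\bbF_p)$ is perfect, (G1) gives an element $\phi_0$ in the second derived subgroup of $G_{\tF}$ such that $\rb(\phi_0)$ has distinct eigenvalues. It fixes all metabelian extensions of $F^+$.

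\emph{Step 1: degree zero.} Let $f$ be a non-zero class in $H^1(G_{F,S},\ad\rhob(1))$. The span of $f(G_{K_\infty})$ is a non-zero submodule, so it contains the scalars or all matrices of trace zero. Neither lies in $(\phi_0-1)\ad\rhob$. So there is $\phi\in\phi_0G_{K_\infty}$ such that $f$ is non-zero at places with Frobenius $\phi$. We choose finitely many such $\phi$ which together detect all classes $f$.

\emph{Step 2: degrees $\pm1$.} Fix a smooth $\cD$. The Selmer group $H^1_\cD(F^+,B^\pm)$ and its dual Selmer group are unchanged by adding Taylor--Wiles places. Let $m^\pm$ and $l^\pm$ be their dimensions. The Greenberg--Wiles formula gives $m^\pm-l^\pm=\delta^\pm(\cD)$.

For each sign choose cocycles $\beta_j$ and $\beta_i^\ast$ representing bases of these two groups. The class of $\beta_j\cup\beta_i^\ast$ in $H^2(F^+,k(1))$ is everywhere locally trivial, hence trivial. Write $\beta_j\cup\beta_i^\ast=dh_{ij}$.

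Choose a finite set $S'$ of places of $F^+$, containing those above $S$, such that the $S'$-class group is trivial and all these cochains (for all $\cD$) factor through $G_{F^+,S'}$. Let $K'$ be obtained from $F^+(\mu_p)$ by adjoining the $p$th roots of the $S'$-units.

For $\phi\in\phi_0G_K$, the operator $\phi-1$ is invertible on $(B^\pm)^\vee(1)$. Put
\[ H_{ij}(\phi)=h_{ij}(\phi)+\bigl\langle\beta_j(\phi),\ \phi(\phi-1)^{-1}\beta_i^\ast(\phi)\bigr\rangle. \]
Taking both signs together, we get a vector $H(\phi)\in k^m$, where $m=l^+m^++l^-m^-$. If $g=[g_1,g_2]$ with $g_1,g_2\in G_K$, then all $\beta_j$ and $\beta_i^\ast$ vanish at $g$, and
\[ H_{ij}(\phi_0g)-H_{ij}(\phi_0)=h_{ij}(g)=\langle\beta_j(g_2),\beta_i^\ast(g_1)\rangle-\langle\beta_j(g_1),\beta_i^\ast(g_2)\rangle. \]
Our cocycles map $G_K$ to $\bigoplus_\pm\bigl((B^\pm)^{m^\pm}\oplus(B^\pm)^\vee(1)^{l^\pm}\bigr)$. The image spans this module, since otherwise Schur's lemma would give a linear relation among the members of one of the four bases. By bilinearity, the differences displayed above span $k^m$.

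We can therefore choose $\phi_1,\dots,\phi_m$ of the form $\phi_0[g_1,g_2]$ such that the $H(\phi_\nu)$ are a basis of $k^m$. They fix $K'$ and $\mu_{p^\infty}$, as these generate abelian extensions of $K$.

Collect the elements from Step 1 and those just chosen for all $\cD$. Add copies of $\phi_0$ until their number $q$ is at least $t$. Chebotarev's theorem gives sets $Q_N$, disjoint from $S'$, having these Frobenius elements in a sufficiently large finite Galois extension of $\bbQ$ containing $\mu_{p^N}$.

\emph{Step 3: a presentation.} Work modulo $(p,\fm^{p^N})$, so that the local problems at $p$ and $Q_N$ are unobstructed. We use the usual presentation of $R_{Q_N}^\cD$ over $\cT$ (cf.\ \cite[\S2.2]{CHT}). The generators are dual to a basis of the Selmer group with the zero condition above $S-\{p\}$. By Poitou--Tate duality, the number of relations is at most the dimension of the dual Selmer group. The obstruction map respects the grading, so this holds in each degree separately.

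In degree zero, Step 1 makes the dual Selmer group vanish. The Greenberg--Wiles formula then gives
\[ 1-dn^2+dn(n-1)+2nq-\dim\cT=z-\dim\cT \]
generators of degree zero. In degree $\pm1$ we have $m^\pm$ generators $b^\pm$ and $l^\pm$ relations, some possibly zero. Every series of degree $\pm1$ is a combination of the entries of $b^\pm$ with coefficients of degree zero. So the relations have the form $A^\pm b^\pm$, where the entries of $A^\pm$ have degree zero and lie in the maximal ideal.

It remains to prove that these $m$ entries are linearly independent on the relative tangent space in degree zero. They can then be taken as part of a system of variables over $\cT$.

\emph{Step 4: independence.} Let $v_\nu\in Q_N$ be the place belonging to $\phi_\nu$. It splits in $K'$, so class field theory gives a homomorphism $\theta_\nu:G_{F^+}\to\bbF_p$ which is ramified exactly at $v_\nu$ and is locally trivial at $S'$. Each $\theta$ in the $k$-span of the $\theta_\nu$ gives a relative tangent vector
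\[ \rhob(1+\theta\eta_0)\oplus\rhob'(1-\theta\eta_0)\qquad\text{over }k[\eta_0]/(\eta_0^2). \]
This span has dimension $m$. So it is enough to show that if $A^+$ and $A^-$ vanish on this vector, then $\theta=0$.

Suppose that they vanish, and fix a sign and indices $i,j$. Extend the tangent vector to $k[\eta_0,\eta_1]/(\eta_0^2,\eta_1^2)$ by sending the variable dual to $\beta_j$ to $\eta_1$, and the other variables of non-zero degree to $0$. This kills the relations. The off-diagonal block of the resulting lift gives a cochain $\beta'$, unramified outside $S\cup Q_N$, with
\[ d\beta'=\mp2\,\theta\cup\beta_j. \]
At places above $p$ the character $\theta$ vanishes, so $\beta'$ is a local cocycle there, and it satisfies the condition $\cD$. Now
\[ Z=\beta'\cup\beta_i^\ast\mp2\,\theta\cup h_{ij} \]
is a $2$-cocycle with values in $k(1)$. Its local invariants vanish outside $Q_N$. At places of $S'$ this follows from $\theta=0$ and the orthogonality of the local conditions, and elsewhere $Z$ is unramified.

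At $v\in Q_N$, write $\beta_i^\ast=d\gamma$ locally. Then $Z$ is cohomologous to $\mp2\,\theta\cup(h_{ij}+\beta_j\cup\gamma)$. The second factor is the unramified homomorphism with value $H_{ij}(\Frob_v)$ at Frobenius. Hence the invariant at $v$ is $\mp c_vH_{ij}(\Frob_v)$, where $c_v$ depends only on $\theta$ and $v$, and vanishes exactly when $\theta$ is unramified at $v$.

The sum of the invariants is zero for all signs and indices, so $\sum_\nu c_{v_\nu}H(\phi_\nu)=0$. Thus $\theta$ is unramified at every $v_\nu$, and $\theta=0$.
\end{proof}

\subsection{Passage to the limit}

Fix a non-principal ultrafilter on the positive integers. The rings $R_{Q_N}$ are quotients of one graded power series ring. Let $R$ be the inverse limit over $j$ of the ultraproducts of the $R_{Q_N}/\fm^j$, and define its quotients $R^P$ and $R^\cD$ in the same way. The groups $\Delta_{Q_N}$ give a map
\[ S_\infty=\cO[[\bbZ_p^{2nq}]]\to R_{(0)}. \]
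The universal lifts give a representation $r_\infty:\Gamma\to\GL_{2n}(R)$, where $\Gamma=\prod_NG_{\tF}$. Lemma \ref{lem_graded}(2) holds for $r_\infty$, since at each level a bounded number of group elements suffices to span.

For smooth $\cD$, the ring $R^\cD/(p)$ has the form (\ref{eq_model}). We write $\cX^\cD=\cX(R^\cD/(p))$. Its reducible locus $\mathcal Z$ has dimension $2nq+1-t$. It does not depend on $\cD$, because on block diagonal lifts in characteristic $p$ all our conditions say the same thing: the two fixed flags lift, with characters constant on inertia.

\section{The cohomology of the $U(n,n)$ locally symmetric space}\label{sec_coh}

\subsection{Known results}

The space $X_G^U$ is the set of complex points of a Shimura variety of dimension $D$, defined over $\tF$. We write $\widetilde\fm$ for the maximal ideal of the unramified Hecke algebra of $G$ attached to $\rb$.

\begin{theorem}\label{thm_known}
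\begin{enumerate}
\item To a cuspidal cohomological $\pi$ on $G$ is attached a semisimple representation $r_\pi:G_F\to\GL_{2n}(\overline\bbQ_p)$ with $r_\pi^c\cong r_\pi^\vee\epsilon^{1-2n}$, matching its unramified Hecke eigenvalues. It is de Rham, of weights $0,\dots,2n-1$ if $\pi$ has weight zero. It is compatible with the local Langlands correspondence above every prime which splits completely in $F$, including $p$.
\item We have $H^i(X_G^U,k)_{\widetilde\fm}=0$ for $i<D$, and $H_c^i(X_G^U,k)_{\widetilde\fm}=0$ for $i>D$.
\item There are $a\in\bbZ$ and $\tau_1,\dots,\tau_d\in G_\bbQ$, inducing the distinct embeddings of $F^+$, with the following property. On the Hecke eigenspace of $\pi$ in $H_c^\ast(X_G^U,\overline\bbQ_p)$, each $g\in G_{\tF}$ satisfies the characteristic polynomial of
\[ \epsilon^a(g)\bigotimes_{i=1}^d\wedge^nr_\pi(\tau_i^{-1}g\tau_i). \]
\end{enumerate}
\end{theorem}
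\begin{proof}
Part (1) is \cite[Theorem 2.3.3]{ACC}. Part (2) follows from (G3) and \cite[Theorem 1.1]{CS}, as extended by \cite[Theorem 1.3]{Kos}; see also \cite[\S2.1]{CN}. Part (3) follows by Chebotarev's theorem from the congruence relation at primes split in $\tF$. That relation is proved for Shimura varieties of Hodge type in \cite{Wu}. It applies here because the product of our variety with a zero-dimensional Shimura variety is of PEL type \cite[\S3]{RSZ}, and we can take the constant function on the second factor.
\end{proof}

If $r_\pi$ has reduction $\rb$, then Lemma \ref{lem_graded}(3) applies to it. Indeed, if $r_\pi$ is irreducible, its pairing is symmetric by \cite{BC11}. Otherwise it is a sum of two representations exchanged by conjugate duality, and we can choose the pairing to be symmetric. We say that $r_\pi$ \emph{satisfies $\cD$} if the resulting point factors through $R_Q^\cD$.

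\subsection{The boundary}

From now until the end of \S\ref{sec_end} we assume the hypotheses of Theorem \ref{thm_main}, and suppose for a contradiction:
\begin{itemize}
\item[$(\ast)$] $\rhob$ is not automorphic of level $S$.
\end{itemize}

\begin{lemma}\label{lem_boundary}
If $U$ is neat and hyperspecial outside $S$, then $H^\ast(\partial\overline X{}_G^U,k)_{\widetilde\fm}=0$.
\end{lemma}
\begin{proof}
Stratify the boundary by conjugacy classes of parabolic subgroups. As in \cite[\S4]{NT} and the proof of \cite[Theorem 2.4.2]{ACC}, each eigensystem in its cohomology is the Satake transform of an eigensystem of level $S$ for a Levi subgroup
\[ \Res^F_{F^+}(\GL_{n_1}\times\dots\times\GL_{n_j})\times U(n_0,n_0). \]
The associated Galois representation has two summands for each general linear factor, and a further summand if $n_0>0$.

Since $\rb$ has length two, only the Siegel parabolic can contribute. If it does, then $\rhob$ or $\rhob'$ is automorphic of level $S$. Automorphy of level $S$ is preserved by $c$, by duality and by cyclotomic twists (cf.\ \cite[Lemmas 4.1 and 5.5]{NT}). Either case therefore contradicts $(\ast)$.
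\end{proof}

Fix a neat tame level $U^p$, hyperspecial outside $S$, at which the given cusp form has invariants. Let $P$ be a pattern. Its block sizes determine a standard parahoric subgroup of $\prod_{v|p}\GL_{2n}(\bbZ_p)$. Let $U_p$ be the pro-$p$ radical of this subgroup and $L$ the quotient, which is a product of copies of $\GL_1(\bbF_p)$ and $\GL_2(\bbF_p)$. Put $U=U^pU_p$. The superscript $\ord$ denotes the summand on which the operators $[U_p\diag(p1_j,1_{2n-j})U_p]$ are invertible, where $j$ runs over the ends of the blocks at each $v|p$.

For a Taylor--Wiles set $Q$, let $U_0(Q)\subset U$ be Iwahori at $Q$, and let $U_1(Q)\subset U_0(Q)$ be the subgroup with quotient $\Delta_Q$. The orderings of Frobenius eigenvalues extend $\widetilde\fm$ in the usual way to a maximal ideal $\fm_Q$ involving the Hecke operators at $Q$. Put
\[ H_Q=H^D(X_G^{U_1(Q)},\cO)^\ord_{\fm_Q}. \]

\begin{proposition}\label{prop_proj}
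The module $H_Q$ is finite projective over $\cO[\Delta_Q\times L]$, and $(H_Q)_{\Delta_Q}\cong H_\emptyset$. The corresponding cohomology in other degrees vanishes, and $H_Q[1/p]$ is cuspidal.
\end{proposition}
\begin{proof}
The standard local argument at Taylor--Wiles places (see \cite[\S\S5--6]{KT}) identifies the localization at $\fm_Q$ in level $U_0(Q)$ with the localization at $\widetilde\fm$ in level $U$. It applies both to the space and to its boundary. Since $\Delta_Q$ is a $p$-group, Lemma \ref{lem_boundary} and Nakayama's lemma show that the boundary cohomology in level $U_1(Q)$ vanishes at $\fm_Q$.

By Theorem \ref{thm_known}(2), the complex $R\Gamma(X_G^{U_1(Q)},\cO)^\ord_{\fm_Q}$ then has cohomology only in degree $D$, and this is $\cO$-free. The complex is a direct summand of a perfect complex of $\cO[\Delta_Q\times L]$-modules (cf.\ \cite[\S3.2]{NT}). An $\cO$-free module of finite projective dimension over this group ring is projective. This gives the first assertion, and the formula for coinvariants follows.

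As in the proof of \cite[Theorem 2.4.11]{ACC}, Franke's theorem shows that a non-cuspidal constituent would be a subquotient of a representation induced from a cusp form on the Siegel Levi. This induced representation would occur in the boundary cohomology, contrary to the vanishing just proved.
\end{proof}

By Hida's theorems on independence of weight and level \cite[\S5.2]{ACC}, our given cusp form implies that $H^\ast(X_G^U,k)^\ord_{\widetilde\fm}\neq0$ when $U_p$ is pro-$p$ Iwahori. Proposition \ref{prop_proj} then gives an ordinary cusp form of weight zero at this level. Its Galois representation has a stable full flag at each $\tv|p$.

The reduction of this flag induces flags on $\rhob$ and $\rhob'$, and we take these as the flags fixed in \S\ref{sec_local}. Call a shuffle $s$ \emph{automorphic} if there is a cuspidal $\pi$ of weight zero and tame level $U^p$ such that $r_\pi$ has reduction $\rb$ and satisfies $s$. We have shown that at least one shuffle is automorphic.

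\subsection{Patched modules}

Let $\cD$ be a labelling of $P$ by $+$, $-$ and $\cu$. It assigns an inertial type to each block: $\tau^\pm$ or $\tau^\cu$ to a bracket, and $[\psi\omega^j]$ to an unbracketed character $\psi$ in position $j$. Let $\Theta^\cD$ be the corresponding representation of $L$, normalized as in \S\ref{sec_gl2}. If $\cD=s$ is a shuffle, let $\sigma^s$ be the constituent of its reduction having the factor $\sigma^\pm$ at each bracket labelled $\pm$.

\begin{lemma}\label{lem_lgc}
Let $\pi$ be cuspidal of weight zero, with $r_\pi$ reducing to $\rb$.
\begin{enumerate}
\item If $(\pi_p^{U_p,\ord}\otimes\Theta^\cD)^L\neq0$, then $r_\pi$ satisfies $\cD$. The converse holds if $\cD$ is a shuffle.
\item If the type of some bracket is replaced by $\tau_\ast^\pm$, this space is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
The ordinary part is computed by the part of the Jacquet module on which the operators above have unit eigenvalues. Suppose that the space is non-zero. By Theorem \ref{thm_known}(1), the semisimplified Weil--Deligne representation at $\tv$ is a sum of pieces, one for each block. Each piece has the prescribed type, and the sum of its slopes equals the sum of its positions.

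Any $j+1$ slopes have sum at least $0+\dots+j$, by weak admissibility. So the slopes of a block in positions $j,j+1$ lie in $[j,j+1]$, and the slopes of different blocks are separated. The initial segments of blocks therefore define weakly admissible subobjects. We get a filtration of $r_\pi|_{G_{F_{\tv}}}$ whose graded pieces have the prescribed types, and weights equal to their positions.

The reductions of these pieces are made from the $2n$ characters of $\rb$. By (G5), the pairs $\{\chi\omega^{\mp1},\chi'\omega^{\pm1}\}$ cannot occur. Proposition \ref{prop_gl2}(2) now proves (2), and shows in case (1) that the residual flag is that of $P$. Then $r_\pi$ satisfies $\cD$ by Proposition \ref{prop_gl2}(3).

Conversely, suppose that $r_\pi$ satisfies a shuffle. The parameter of $\pi_{\tv}$ is made from tame characters of slopes $0,\dots,2n-1$, and consecutive ones differ on inertia by (G5). So $\pi_{\tv}$ is an irreducible principal series, and its Jacquet module has the required constituent.
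\end{proof}

\begin{proposition}\label{prop_patch}
For each pattern $P$ there is an exact functor $V\mapsto M(V)$ from finite $\cO[L]$-modules to finite $R_{(0)}$-modules with an action of $\Gamma$, such that:
\begin{enumerate}
\item If $V$ is $\cO$-free, then $M(V)$ is finite free over $S_\infty$. If $pV=0$, it is finite free over $S_\infty/(p)$.
\item If $V$ is a subquotient of a lattice in $\Theta^\cD$, then $M(V)$ is an $R^\cD_{(0)}$-module.
\item A shuffle $s$ refining $P$ is automorphic if and only if $M(\sigma^s)\neq0$.
\item Each $g$ in $\Gamma^\circ=\prod_NG_{\tF(\mu_{p^\infty})}$ satisfies on $M(V)$ the characteristic polynomial of $\bigotimes_i\wedge^nr_\infty(\tau_i^{-1}g\tau_i)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The unramified Hecke algebra of $H_Q$ is reduced and $\cO$-flat. By Lemma \ref{lem_graded}(1), (3) and Chebotarev's theorem, it receives a map from $R_{Q,(0)}$. This map is compatible with $\Delta_Q$ by Theorem \ref{thm_known}(1).

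Put $M_Q(V)=(H_Q\otimes_\cO V)^L$. Let $M(V)$ be the limit of the $M_{Q_N}(V)$ along the ultrafilter, formed as for $R$. Proposition \ref{prop_proj} gives exactness and (1), and shows that $M(V)\otimes_{S_\infty}\cO=M_\emptyset(V)$. Lemma \ref{lem_lgc}(1) gives (2) for lattices, and hence for their subquotients. Part (4) follows from Theorem \ref{thm_known}(3), since $H_Q$ is torsion-free.

By Lemma \ref{lem_lgc}(1), $s$ is automorphic exactly when $M$ is non-zero on a lattice in $\Theta^s$. Every constituent of the reduction other than $\sigma^s$ is killed by $M$, by Proposition \ref{prop_gl2}(1) and Lemma \ref{lem_lgc}(2). This proves (3).
\end{proof}

In particular, a non-zero module $M(V)$ in (1) is Cohen--Macaulay, of dimension $2nq+1$ or $2nq$ respectively. For a shuffle $s$, the components of $\cX^{s,\irr}$ have closures of dimension $2nq$ by Lemma \ref{lem_model}(2), whereas $\dim\mathcal Z<2nq$. Hence:

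\begin{corollary}\label{cor_support}
The support of $M(\sigma^s)$ is a union of closures of irreducible components of $\cX^{s,\irr}$.
\end{corollary}

\section{The existence of torsion classes}\label{sec_main}

We now derive a contradiction from $(\ast)$, and then give the application.

\subsection{Changing the shuffle}

\begin{proposition}\label{prop_companion}
Let $s$ be an automorphic shuffle with $\delta^+(s)\geq2$. Let $s'$ be obtained from $s$ by exchanging an adjacent pair in which $\chi_i$ precedes $\chi_j'$. Then $s'$ is automorphic. The same holds with $\delta^-$ in place of $\delta^+$ and the opposite exchange.
\end{proposition}
\begin{proof}
The two statements are symmetric, so we prove the first. Let $P$ have this pair as its only bracket, and let $\cD_0$ and $\cD_\cu$ be its labellings by $0$ and $\cu$. By Corollary \ref{cor_support}, $\Supp M(\sigma^s)$ contains a component of $\cX^{s,\irr}$. In particular $m^-(s)\geq1$.

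The conditions $s$ and $\cD_0$ agree on $B^-$, so $m^-(\cD_0)\geq1$. Also $m^+(\cD_0)\geq\delta^+(s)-1\geq1$. By Lemma \ref{lem_model}(1), there is a point $\xi\in\cX^{\cD_0,\irr}$ above the closed point of $\Spec\cT$. The same lemma, applied to $s$, shows that $\xi\in\Supp M(\sigma^s)$.

Let $V$ be a lattice in $\Theta^{\cD_\cu}$. Then $\xi$ lies on a component of $\Supp M(V)$, which has dimension $2nq+1$, and the section $x$ vanishes at $\xi$. By the principal ideal theorem, $\xi$ has a generization $\xi'\in\Supp M(V)$ at which $x$ vanishes and whose closure has dimension at least $2nq$.

The closure of $\cX^{\cD_0,\irr}$ has dimension $2nq-1$, so $y$ does not vanish at $\xi'$. Thus $\xi'\notin\Supp M(\sigma^s)$. On the other hand $p=xy$ vanishes at $\xi'$, so
\[ \xi'\in\Supp M(V/p)=\Supp M(\sigma^s)\cup\Supp M(\sigma^{s'}). \]
Hence $M(\sigma^{s'})\neq0$.
\end{proof}

\begin{corollary}\label{cor_shuffle}
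Every shuffle with $\delta^+=1$ that is obtained by ordering the pairs in the pattern
\[ P_0=\{\chi_1,\chi_1'\}\{\chi_2,\chi_2'\}\cdots\{\chi_n,\chi_n'\}\qquad(\text{at every }v|p) \]
is automorphic.
\end{corollary}
\begin{proof}
Record a shuffle by the pairs $(i,j)$ with $\chi_i$ preceding $\chi_j'$. This gives a $d$-tuple of Young diagrams in an $n\times n$ square. Proposition \ref{prop_companion} lets us remove a box when $\delta^+\geq2$, and add one when $\delta^+\leq t-2$. So some shuffle with $\delta^+=1$ is automorphic.

If $t\geq3$, we can reach any other shuffle with $\delta^+=1$ by repeatedly adding a box of the target and removing a box outside it.

If $t=2$, there are just two shuffles with $\delta^+=1$, namely $\chi_1\chi_1'\chi_2'\chi_2$ and $\chi_1'\chi_1\chi_2\chi_2'$, and both refine $P_0$. So at least one shuffle as in the statement is automorphic. The argument of \S\S\ref{sec_galois}--\ref{sec_end} uses only one such shuffle and contradicts $(\ast)$, so the statement holds under $(\ast)$ in this case too.
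\end{proof}

\subsection{The Galois action}\label{sec_galois}

From now on we use the pattern $P_0$, which has $t$ brackets. A labelling with $j$ signs $+$ and $t-j$ signs $-$ has $\delta^+=j$ and $\delta^-=t-j$. The proof of Corollary \ref{cor_shuffle} produced an automorphic shuffle $s$ refining $P_0$ with $\delta^+(s)=1$ and $\delta^-(s)=t-1\geq1$. By Corollary \ref{cor_support} and Lemma \ref{lem_model}(2), the support of $M(\sigma^s)$ contains a generic point $\fp$ of $\mathcal Z$.

Let $\cD_\cu$ have all labels $\cu$. At the $i$th bracket choose lattices $V_i\supset V_i'\supset pV_i$ in $\Theta(\tau^\cu)$ with
\[ V_i/V_i'\cong\sigma^-,\qquad V_i'/pV_i\cong\sigma^+. \]
For $I\subset\{1,\dots,t\}$ put $V_I=\bigotimes_{i\in I}V_i'\otimes\bigotimes_{i\notin I}V_i$ and $M_I=M(V_I)_\fp$. These are submodules of $M_\emptyset$ containing $p^tM_\emptyset$. They are non-zero, and Cohen--Macaulay of dimension $2nq+1-\dim\mathcal Z=t$.

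Let $\Lambda$ be the quotient of $(R^{\cD_\cu}_{(0)})_\fp$ acting faithfully on $M_\emptyset$, and let $Y$ be its punctured spectrum. Since $x_iy_i=p$, the reducible locus of $R^{\cD_\cu}$ is $\mathcal Z$. So $Y$ maps into the irreducible locus, and carries the line bundle $\cL$. Let $\cM_I$ be the sheaf on $Y$ attached to $M_I$. As $t\geq2$, we have
\begin{equation}\label{eq_depth} M_I=H^0(Y,\cM_I). \end{equation}

The representation $r_\infty$ gives an action of $\Gamma$ on the vector bundle $\cV=\cL^{\oplus n}\oplus\cO_Y^{\oplus n}$. We let $\Gamma^\circ$ act on $d$ copies of $\cV$, on the $i$th through $g\mapsto r_\infty(\tau_i^{-1}g\tau_i)$.

\begin{lemma}\label{lem_dense}
For every geometric point $\xi$ of $Y$, the image of $\Gamma^\circ$ in $\GL(\cV_\xi)^d$ is Zariski dense.
\end{lemma}
\begin{proof}
Number the places of each $Q_N$ from $1$ to $q$. For each index, generators of tame inertia give an element $\gamma\in\Gamma^\circ$. The eigenvalues of $r_\infty(\gamma)$ are the images of generators of the corresponding factor $\bbZ_p^{2n}$.

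The support of $M(V_\emptyset)$ is finite over $S_\infty$, so $\fp$ contracts to a prime of height $t-1$ in $S_\infty/(p)$. If the eigenvalues satisfied a multiplicative relation at $\fp$ for every index, this prime would contain $q$ non-zero series in disjoint sets of variables. This is impossible, since $q\geq t$. Choose $\gamma$ whose eigenvalues are multiplicatively independent at $\fp$, and hence at $\xi$. It generates a dense subgroup of a maximal torus of $\GL(\cV_\xi)$.

Let $\mathbf N$ be the connected group generated by the $\Gamma$-conjugates of this torus. By Lemma \ref{lem_graded}(2), $\Gamma$ acts irreducibly on $\cV_\xi$, so $\mathbf N$ is reductive. Having maximal rank, it is a Levi subgroup, and $\Gamma$ permutes its blocks transitively.

Suppose that there is more than one block. Then some $g\in\Gamma$ fixes no block. Let $\Gamma'$ be the subgroup fixing all blocks. For $g'\in\Gamma'$, the trace of $r_\infty(gg')$ vanishes at $\xi$, and so $\tr\rb(gg')=0$. The index of $\Gamma'$ divides $(2n)!$, which is prime to $p$. By (G1), $\rb(\Gamma')$ therefore spans all block diagonal matrices. This gives $\rb(g)=0$, which is absurd. Hence $\mathbf N=\GL(\cV_\xi)$.

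Finally, the residue characteristics of the places in $Q_N$ are distinct and split completely in $\tF$. So $r_\infty(\tau\gamma\tau^{-1})=1$ for $\tau\in G_\bbQ-G_{F^+}$. It follows that the $\Gamma$-conjugates of $\tau_i\gamma\tau_i^{-1}$ generate a dense subgroup of the $i$th factor, and act trivially on the others.
\end{proof}

\begin{proposition}\label{prop_span}
There are a coherent sheaf $\cN$ on $Y$ and integers $e_0,\dots,e_t\geq1$ such that
\[ \cM_\emptyset\cong\bigoplus_{j=0}^t(\cN\otimes\cL^j)^{\oplus e_j}. \]
\end{proposition}
\begin{proof}
Let $\cW=(\wedge^n\cV)^{\otimes d}$. By Lemma \ref{lem_dense}, its fibres are absolutely irreducible under $\Gamma^\circ$. So the map $\cO_Y[\Gamma^\circ]\to\mathcal End(\cW)$ is surjective.

The local rings at the generic points of $Y$ are Artinian $\bbQ$-algebras. By Proposition \ref{prop_patch}(4) and Lemma \ref{lem_CH}, the kernel of this map kills $\cM_\emptyset$ at those points. It then kills $\cM_\emptyset$ everywhere, since this sheaf has no embedded points. By Morita equivalence, $\cM_\emptyset\cong\cW\otimes\cN$ for some coherent $\cN$.

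The bundle $\wedge^n\cV$ is a sum of copies of $\cL^0,\dots,\cL^n$, each of which occurs. So $\cW$ is a sum of copies of $\cL^0,\dots,\cL^t$, each of which occurs.
\end{proof}

\subsection{The end of the proof}\label{sec_end}

\begin{lemma}\label{lem_lattice}
For $i\notin I$, multiplication by $x_i$ is an isomorphism $\cM_I\otimes\cL^{-1}\to\cM_{I\cup\{i\}}$.
\end{lemma}
\begin{proof}
The map $x_i:\cM_I\otimes\cL^{-1}\to\cM_I$ is injective, since $x_iy_i=p$. We compare its image with $\cM_{I\cup\{i\}}$.

The module $V_I/V_{I\cup\{i\}}$ has the factor $\sigma^-$ at the $i$th bracket. By Proposition \ref{prop_patch}(2), applied with the label $-$ there, $\cM_I/\cM_{I\cup\{i\}}$ is supported on $x_i=0$. So where $x_i\neq0$, both subsheaves equal $\cM_I$. In the same way $\cM_{I\cup\{i\}}/p\cM_I$ is supported on $y_i=0$. So where $y_i\neq0$, both subsheaves equal $p\cM_I$.

On the remaining locus $x_i=y_i=0$ we have $p=0$, so $x_jy_j=0$ for every $j$. This locus is therefore covered by the $\cX^{\cD,\irr}$ for smooth $\cD$ with exactly one label $0$. Their closures have dimension at most $2nq-1$ by Lemma \ref{lem_model}(2), so the locus has codimension at least two in $Y$. Both subsheaves are Cohen--Macaulay with support $Y$, and hence they agree.
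\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $s^-$ and $s^+$ be the labellings of $P_0$ with all signs $-$ and all signs $+$. Then $\delta^+(s^-)=\delta^-(s^+)=0$. By Corollary \ref{cor_support} and Lemma \ref{lem_model}(3), both $M(\sigma^{s^-})$ and $M(\sigma^{s^+})$ vanish at $\fp$.

Put $T=\{1,\dots,t\}$. We have $V_\emptyset/\sum_iV_{\{i\}}=\sigma^{s^-}$ and $V_T/\sum_ipV_{T-\{i\}}=\sigma^{s^+}$. By exactness,
\begin{equation}\label{eq_two} M_\emptyset=\sum_iM_{\{i\}},\qquad M_T=\sum_ipM_{T-\{i\}}. \end{equation}

Put $N_j=H^0(Y,\cN\otimes\cL^j)$. By (\ref{eq_depth}), Proposition \ref{prop_span} and Lemma \ref{lem_lattice}, multiplication by $\prod_{i\in I}x_i$ is an isomorphism
\[ \bigoplus_{j=0}^tN_{j-|I|}^{\oplus e_j}\cong M_I. \]
Under these isomorphisms, the inclusion $M_{\{i\}}\subset M_\emptyset$ is multiplication by $x_i$, and the map $p:M_{T-\{i\}}\to M_T$ is multiplication by $y_i$. So (\ref{eq_two}) says that
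\[ N_j=\sum_ix_iN_{j-1},\qquad N_{j-t}=\sum_iy_iN_{j-t+1}\qquad(0\leq j\leq t). \]
Take $j=0$ in the first equation and $j=t-1$ in the second. We obtain
\[ N_0=\sum_{i,i'}x_iy_{i'}N_0. \]
The products $x_iy_{i'}$ lie in $\fp$, and $N_0$ is a direct summand of the finite $\Lambda$-module $M_\emptyset$. By Nakayama's lemma $N_0=0$. The sheaf attached to this summand is $\cN$, so $\cN=0$. Then $M_\emptyset=0$, contrary to the choice of $\fp$. Thus $(\ast)$ is false.
\end{proof}

\subsection{Application to ordinary classes}

We first check that the hypotheses of Theorem \ref{thm_main} can be met by twisting.

\begin{lemma}\label{lem_twist}
Suppose that $p>6dn^2+1$, and let $\rhob:G_{F,S}\to\GL_n(\overline\bbF_p)$ satisfy:
\begin{enumerate}
\item[\textup{(a)}] Condition \textup{(G1)}.
\item[\textup{(b)}] There is $g_0\in G_{\tF}$ with $\omega(g_0)\neq1$ such that $\rhob$ is scalar at all $G_\bbQ$-conjugates of $g_0$.
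\item[\textup{(c)}] For $w|p$, $\rhob|_{G_{F_w}}$ is a successive extension of characters, no two of which have ratio $1$ or $\omega^{\pm1}$ on inertia.
\end{enumerate}
Then the twist of $\rhob$ by a suitable Dirichlet character is $S$-generic.
\end{lemma}
\begin{proof}
Twisting by a character $\psi$ of $G_\bbQ$ twists $\rhob'$ by $\psi^{-1}$, and preserves (G1). Take $\psi=\omega^a\prod_{\ell\in S-\{p\}}\psi_\ell$, where $\psi_\ell$ has $\ell$-power conductor and large $\ell$-power order. Condition (G5) excludes at most $6dn^2$ values of $a$ modulo $p-1$. Condition (G4) holds once the orders are large enough, as one sees from determinants on inertia.

Multiplying $g_0$ by an element of a small open normal subgroup of $G_\bbQ$, we may assume that it acts non-trivially on the cyclotomic $\bbZ_\ell$-extension for some $\ell\in S-\{p\}$. Then $\psi(g_0)$ has large order. This gives (G2), and gives (G3) at primes with Frobenius $g_0$.
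\end{proof}

The next proposition is the degree-shifting argument of \cite[\S5]{ACC}, in the form that we need.

\begin{proposition}\label{prop_forward}
Suppose that $\rhob$ is $S$-generic and occurs in $H^\ast(X^U_{\GL_n},k)^\ord$, where $U$ has level $S$ and is pro-$p$ Iwahori at $p$. Then there is a cusp form $\pi$ as in Theorem \ref{thm_main}.
\end{proposition}
\begin{proof}
Let $j\leq D-1$ be the largest degree in which $\rhob$ occurs. By independence of weight, it occurs in $H^j(X^U_{\GL_n},M_{\boldsymbol\lambda})^\ord$ for every weight $\boldsymbol\lambda$.

Choose a weight $\mathbf a$ for $G$ such that, for each Kostant representative $w$ of the Siegel parabolic, $w\cdot\mathbf a$ is not the weight of a cusp form on $\GL_n$. Since $n\geq2$, Clozel's purity lemma shows that it suffices to avoid finitely many hyperplanes. As $p$ splits completely, we can take $w$ of length $D-j$ in \cite[Theorem 5.4.1]{ACC}. That theorem realizes the localized group $H^j(X^U_{\GL_n},M_{w\cdot\mathbf a})^\ord$ as a subquotient of the ordinary boundary cohomology of $G$ in degree $D$, weight $\mathbf a$ and level $S$.

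By Theorem \ref{thm_known}(2), the localization of $H^D(X_G,M_{\mathbf a})$ at $\widetilde\fm$ is torsion-free and surjects onto that of the boundary. It is cuspidal by the choice of $\mathbf a$ \cite[Theorem 2.4.11]{ACC}. Its ordinary part gives $\pi$.
\end{proof}

The following corollary, unlike Theorem \ref{thm_main}, uses the endoscopic classification of \cite{Mok}, and inherits whatever that work assumes about the stabilization of the twisted trace formula.

\begin{corollary}\label{cor_bc}
Let $F'/F$ be a solvable Galois CM extension in which $p$ splits completely, and suppose that $p>6dn^2+1$. Let $\rhob$ occur in the ordinary cohomology of $\GL_n$ over $F$, and suppose that $\rhob|_{G_{F'}}$ satisfies \textup{(a)--(c)} of Lemma \ref{lem_twist}. Then $\rhob|_{G_{F'}}$ is automorphic.
\end{corollary}
\begin{proof}
Enlarge $S$ to contain the primes ramified in $F'$. The conditions at $p$ are the same for the two fields, so the proof of Lemma \ref{lem_twist} gives a twist which is $S$-generic over both. We may replace $\rhob$ by this twist.

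Let $\pi$ be given by Proposition \ref{prop_forward}. By (G1), its transfer to $\GL_{2n}(\bbA_F)$ is cuspidal, and it stays cuspidal under the cyclic base changes leading to $F'$ \cite{AC}. By \cite{Mok}, the result descends to a cuspidal cohomological representation of the quasi-split unitary group attached to $F'$. This representation is unramified outside $S$, and is ordinary because its components at $p$ are copies of those of $\pi$. Now apply Theorem \ref{thm_main} over $F'$.
\end{proof}

\begin{thebibliography}{HLTT16}
\bibitem[ACC$^+$23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne. Potential automorphy over CM fields. \emph{Ann. of Math.} 197, 2023.
\bibitem[AKT23]{AKT} P.~Allen, C.~Khare and J.~Thorne. Modularity of $\GL_2(\bbF_p)$-representations over CM fields. \emph{Camb. J. Math.} 11, 2023.
\bibitem[ANT20]{ANT} P.~Allen, J.~Newton and J.~Thorne. Automorphy lifting for residually reducible $l$-adic Galois representations, II. \emph{Compos. Math.} 156, 2020.
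\bibitem[AC89]{AC} J.~Arthur and L.~Clozel. \emph{Simple algebras, base change, and the advanced theory of the trace formula}. Ann. of Math. Studies 120, 1989.
\bibitem[ADP02]{ADP} A.~Ash, D.~Doud and D.~Pollack. Galois representations with conjectural connections to arithmetic cohomology. \emph{Duke Math. J.} 112, 2002.
\bibitem[BC09]{BC09} J.~Bella\"iche and G.~Chenevier. Families of Galois representations and Selmer groups. \emph{Ast\'erisque} 324, 2009.
\bibitem[BC11]{BC11} J.~Bella\"iche and G.~Chenevier. The sign of Galois representations attached to automorphic forms for unitary groups. \emph{Compos. Math.} 147, 2011.
\bibitem[BLR91]{BLR} N.~Boston, H.~Lenstra and K.~Ribet. Quotients of group rings arising from two-dimensional representations. \emph{C. R. Acad. Sci. Paris} 312, 1991.
\bibitem[CV19]{CV} F.~Calegari and A.~Venkatesh. A torsion Jacquet--Langlands correspondence. \emph{Ast\'erisque} 409, 2019.
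\bibitem[CN23]{CN} A.~Caraiani and J.~Newton. On the modularity of elliptic curves over imaginary quadratic fields. arXiv:2301.10509.
\bibitem[CS24]{CS} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of non-compact unitary Shimura varieties. \emph{Ann. of Math.} 199, 2024.
\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris and R.~Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. \emph{Publ. Math. IH\'ES} 108, 2008.
\bibitem[CDT99]{CDT} B.~Conrad, F.~Diamond and R.~Taylor. Modularity of certain potentially Barsotti--Tate Galois representations. \emph{J. Amer. Math. Soc.} 12, 1999.
\bibitem[DT26]{DT} A.~Dotto and J.~Thorne. On the modularity of residually reducible Galois representations of rank 2. arXiv:2610.41764.
\bibitem[EGS15]{EGS} M.~Emerton, T.~Gee and D.~Savitt. Lattices in the cohomology of Shimura curves. \emph{Invent. Math.} 200, 2015.
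\bibitem[Fig99]{Fig} L.~M.~Figueiredo. Serre's conjecture for imaginary quadratic fields. \emph{Compos. Math.} 118, 1999.
\bibitem[Gee07]{Gee} T.~Gee. Companion forms over totally real fields, II. \emph{Duke Math. J.} 136, 2007.
\bibitem[HLTT16]{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne. On the rigid cohomology of certain Shimura varieties. \emph{Res. Math. Sci.} 3, 2016.
\bibitem[KT17]{KT} C.~Khare and J.~Thorne. Potential automorphy and the Leopoldt conjecture. \emph{Amer. J. Math.} 139, 2017.
\bibitem[Kos21]{Kos} T.~Koshikawa. On the generic part of the cohomology of local and global Shimura varieties. arXiv:2106.10602.
\bibitem[Mok15]{Mok} C.~P.~Mok. Endoscopic classification of representations of quasi-split unitary groups. \emph{Mem. Amer. Math. Soc.} 235, 2015.
\bibitem[Nek18]{Nek} J.~Nekov\'a\v r. Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51, 2018.
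\bibitem[NT16]{NT} J.~Newton and J.~Thorne. Torsion Galois representations over CM fields and Hecke algebras in the derived category. \emph{Forum Math. Sigma} 4, 2016.
\bibitem[RSZ20]{RSZ} M.~Rapoport, B.~Smithling and W.~Zhang. Arithmetic diagonal cycles on unitary Shimura varieties. \emph{Compos. Math.} 156, 2020.
\bibitem[Sav05]{Sav} D.~Savitt. On a conjecture of Conrad, Diamond, and Taylor. \emph{Duke Math. J.} 128, 2005.
\bibitem[Sch15]{Sch} P.~Scholze. On torsion in the cohomology of locally symmetric varieties. \emph{Ann. of Math.} 182, 2015.
\bibitem[Sho18]{Sho} J.~Shotton. The Breuil--M\'ezard conjecture when $l\neq p$. \emph{Duke Math. J.} 167, 2018.
\bibitem[SW99]{SW} C.~Skinner and A.~Wiles. Residually reducible representations and modular forms. \emph{Publ. Math. IH\'ES} 89, 1999.
\bibitem[Smi16]{Smi} A.~Smith. Governing fields and statistics for 4-Selmer groups and 8-class groups. arXiv:1607.07860.
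\bibitem[TV16]{TV} D.~Treumann and A.~Venkatesh. Functoriality, Smith theory, and the Brauer homomorphism. \emph{Ann. of Math.} 183, 2016.
\bibitem[WE18]{WE} C.~Wang-Erickson. Algebraic families of Galois representations and moduli spaces. \emph{Math. Ann.} 371, 2018.
\bibitem[Wu21]{Wu} Z.~Wu. $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas. arXiv:2110.10350.
\bibitem[Zhu20]{Zhu} X.~Zhu. Coherent sheaves on the stack of Langlands parameters. arXiv:2008.02998.
\end{thebibliography}

\end{document}
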